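# The sharp Sobolev inequality for the Dirac operator, and a counterexample to the strict spinorial Aubin inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Raulot proved a Sobolev inequality for invertible Dirac operators on closed spin manifolds, with leading constant arbitrarily close to the Euclidean one. We prove it with exactly the Euclidean constant, for every Lipschitz metric and without invertibility. For smooth metrics, the remainder can be taken of finite rank if $n\le5$ or the metric is locally conformally flat. For $n\ge6$ we find the optimal Lebesgue exponent of the remainder and the exact threshold for its coefficient. Finally, on a long product $S^1\times S^{n-1}$ with the antiperiodic spin structure, no remainder is needed. Hence, in every dimension $n\geq2$, equality in the spinorial Aubin inequality does not characterize the sphere, and the spinorial Yamabe problem can have no minimizer.

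## 1. Introduction

Let $(M,g)$ be a closed connected Riemannian spin manifold of dimension $n\ge2$, with Dirac operator $D$. Write $\langle\cdot,\cdot\rangle$ for the real part of the Hermitian product, and $(\varphi,\psi)=\int\langle\varphi,\psi\rangle$. With $\omega_n=\operatorname{Vol}(S^n)$, put
$$
q=\frac{2n}{n+1},\qquad p=\frac{2n}{n-1},\qquad K=\frac2n\,\omega_n^{-1/n},\qquad 
\mathcal E(\varphi)=|(D\varphi,\varphi)|-K\|D\varphi\|_q^2 .
$$

### Previous results

The main theorem of Raulot [R] says that if $D$ is invertible, then for every $\eta>0$ there is $B_\eta$ with
$$
|(D\varphi,\varphi)|\le (K+\eta)\|D\varphi\|_q^2+B_\eta\|\varphi\|_q^2 .\tag{1.1}
$$
He also gives a version for the chiral bag boundary condition, with constant $2^{1/n}K+\eta$. The appendix of [M] contains another Sobolev-type inequality for $D$. I have not compared its precise statement with the results below, and I claim no novelty for removing invertibility alone. I know of no previous result with $\eta=0$ on general manifolds.

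On the round sphere $\mathcal E\le0$, by the inequalities of Hijazi and Bär (see [A2]). Wang and Zhang [WZ] proved a quantitative stability version of this. For the scalar Sobolev inequality, the passage to $\eta=0$ is the theorem of Hebey and Vaugon [HV], and the optimal remainder is due to Li and Ricciardi [LR].

The question whether the remainder can be omitted concerns the Bär–Hijazi–Lott invariant
$$
\lambda^+_{\min}=\inf_{\tilde g\in[g]}\lambda_1^+(\tilde g)\operatorname{Vol}(\tilde g)^{1/n}
=\inf_{(D\varphi,\varphi)>0}\frac{\|D\varphi\|_q^2}{(D\varphi,\varphi)} .
$$
One always has $\lambda_{\min}^+\le K^{-1}$ [A1, AGHM], and strict inequality yields a minimizing spinor [A2]. Strict inequality is known, for example, under a condition on the mass endomorphism [AHM] and for certain perturbations of the sphere [IX].

Whether equality characterizes the round sphere is posed as an open problem in [SX], and is still listed as open by Wei and Xu [WX]. The latter paper acknowledges a gap in the proof of strict inequality proposed in [SX] for $n\geq 6$ and metrics that are not locally conformally flat.

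### New results

All inequalities below are for $\varphi\in W^{1,q}$.

**Theorem 1.** *Let $g$ be a Lipschitz metric on $M$. There is $B$ such that*
$$
|(D\varphi,\varphi)|\le K\|D\varphi\|_q^2+B\|\varphi\|_q^2 .
$$
*On a smooth compact Riemannian spin manifold with boundary and a chirality operator, the same holds with $2^{1/n}K$ in place of $K$, for spinors satisfying the chiral bag condition. Neither statement assumes that $D$ is invertible.*

For smooth $g$, let $\Pi_N$ be the spectral projection of $D$ onto $[-N,N]$. It has finite rank, and $\|\Pi_N\varphi\|_2\le C_N\|\varphi\|_1$. Let $W$ be the Weyl tensor, with $|W|^2=\sum W_{ijkl}^2$. For $\xi\in\Sigma_yM$ put
$$
\mathcal W_y(\xi)=4|W|^2|\xi|^2-3\sum_{k,l}\Big|\sum_{i,j}W_{klij}\,e_i\cdot e_j\cdot\xi\Big|^2 .
$$
For $n\ge6$ define
$$
r=\frac{2n}{n+3},\qquad \kappa_n=\frac{2^{-n}\omega_n}{96(n-2)(n-4)},\qquad 
J=\int_{\mathbb R^n}(1+|x|^2)^{-\frac{n(n-1)}{n+3}}dx,
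$$
$$
A_*=\kappa_nJ^{-2/r}\max_{y\in M,\ |\xi|=1}\mathcal W_y(\xi).
$$

**Theorem 2.** *Let $g$ be smooth.*

*(a) If $n\le5$, or if $g$ is locally conformally flat, there are $B,N$ such that $\mathcal E(\varphi)\le B\|\Pi_N\varphi\|_2^2$.*

*(b) If $n\ge6$, then for every real $A>A_*$ there are $B,N$ such that*
$$
\mathcal E(\varphi)\le A\|\varphi\|_r^2+B\|\Pi_N\varphi\|_2^2 .
$$

*(c) If $n\geq 6$ and $A<A_*$, the inequality $\mathcal E(\varphi)\le A\|\varphi\|_r^2+B\|\varphi\|_s^2$ fails for every $B$ and every $1\le s<r$. If $A_*>0$, then $\lambda_{\min}^+<K^{-1}$.*

Both signs of $A_*$ occur in each dimension $n\ge6$.

* On a nonflat manifold with a parallel spinor, such as $K3\times T^{n-4}$, the second term of $\mathcal W$ vanishes on that spinor. Thus $A_*>0$, and the exponent $r$ cannot be lowered.
* On $S^k\times S^{n-k}$, $2\le k\le n-2$, the Weyl tensor is diagonal in the basis $e_i\wedge e_j$. Thus $\mathcal W(\xi)=-2|W|^2|\xi|^2$, and a finite-rank remainder suffices.

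The endpoint $A=A_*$ is not decided here. Wei and Xu [WX] had already found that the energy of a bubble involves a quadratic expression in $W$ that contains a Clifford four-form and can have either sign. What is new in (b) is an upper bound valid for all spinors.

**Theorem 3.** *Let $n\ge2$. Give $M_L=(\mathbb R/L\mathbb Z)\times S^{n-1}$ the product metric and the product of the bounding spin structures, so that spinors are antiperiodic along $\mathbb R/L\mathbb Z$. There is $L_0(n)$ such that for $L\ge L_0(n)$,*
$$
|(D\varphi,\varphi)|<K\|D\varphi\|_q^2\qquad\text{for all }\varphi\ne0 .\tag{1.2}
$$
*Consequently $\lambda_{\min}^+(M_L)=\frac n2\omega_n^{1/n}=\lambda^+_{\min}(S^n)$, and neither infimum defining it is attained.*

This answers the open problem above in the negative, in every dimension. It also shows that on $M_L$ the hypothesis of Raulot's existence criterion for the nonlinear Dirac equation fails for every positive weight. The proof of Theorem 3 is in Section 6 and uses only Section 2.

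## 2. Euclidean facts

Let $\gamma_1,\dots,\gamma_n$ be the skew-Hermitian Clifford matrices, with $\gamma_i\gamma_j+\gamma_j\gamma_i=-2\delta_{ij}$. Put $\gamma(x)=\sum x_i\gamma_i$ and $D_0=\sum\gamma_i\partial_i$. Then
$$
\langle\gamma(x)\xi,\xi\rangle=0,\qquad \langle\gamma(x)\xi,\gamma(y)\xi\rangle=(x\cdot y)|\xi|^2 .
$$
Let $X=\dot W^{1,q}(\mathbb R^n)\subset L^p$. By the Calderón–Zygmund and Hardy–Littlewood–Sobolev inequalities, $D_0:X\to L^q$ is an isomorphism. Its inverse is convolution with $G(x)=-\gamma(x)/(\omega_{n-1}|x|^n)$. We use the norm $\|v\|_X=\|D_0v\|_q$.

The *bubble* with centre $a$, scale $\varepsilon>0$ and constant spinor $\xi$ is
$$
U=\rho\,(\varepsilon-\gamma(x-a))\xi,\qquad \ell=(\varepsilon^2+|x-a|^2)^{1/2},\qquad \rho=\varepsilon^{\frac{n-1}2}\ell^{-n}.
$$
With $V=\varepsilon/\ell^2$ and $F=D_0U$, direct computation gives
$$
F=nVU,\qquad |U|=V^{\frac{n-1}2}|\xi|,\qquad \int V^n=I:=2^{-n}\omega_n .
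$$
For $\xi\neq0$ it follows that
$$
(F,U)=K\|F\|_q^2,\qquad K\|F\|_q^{2-q}|F|^{q-2}F=U .\tag{2.1}
$$

Under stereographic projection, the bubbles are the conformal images of the $-\frac12$-Killing spinors. We use the following result, which is [WZ, Theorem 1.1] together with the equality case recalled there.

**Stability theorem (Wang–Zhang).** *For $n\ge2$ there is $c_0>0$ such that every $v\in X$ can be written as $v=U+w$, with $U$ a bubble (possibly zero) and*
$$
\delta(v):=K\|v\|_X^2-(D_0v,v)\ \ge\ c_0\|w\|_X^2 .\tag{2.2}
$$

The substitution $x\mapsto-x$ shows that this also holds for the matrices $-\gamma_i$. In particular $|(D_0v,v)|\le K\|v\|_X^2$. Changing the sign of Clifford multiplication replaces $D$ by $-D$, and leaves $\mathcal W$ and $\Pi_N$ unchanged. It therefore suffices to prove our upper bounds with $(D\varphi,\varphi)$ in place of its absolute value.

## 3. Bubbles in normalized charts

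In an orthonormal frame $(e_i)$,
$$
D=\sum_i\gamma_i\partial_{e_i}+\frac14\sum_{i,j,k}g(\nabla_{e_i}e_j,e_k)\gamma_i\gamma_j\gamma_k .\tag{3.1}
$$
For a Lipschitz metric we use Lipschitz frames, and (3.1) defines an operator with bounded zero-order term. It is symmetric and conformally covariant, and $D(\chi\varphi)=\chi D\varphi+\nabla\chi\cdot\varphi$. Hence $\langle D(\chi\varphi),\chi\varphi\rangle=\chi^2\langle D\varphi,\varphi\rangle$ for real $\chi$.

Every $y\in M$ is the origin of a chart in which
$$
g=\Omega^2e^{H},\qquad \Omega(0)=1,\qquad H(0)=0,\qquad \operatorname{tr}H=0 .
$$
Here $\Omega=(\det g)^{1/(2n)}$ and $H$ is a symmetric matrix. We use three kinds of such charts, each with radius and bounds uniform in $y$.

* **(L)** If $g$ is Lipschitz, affine changes of a finite atlas give Lipschitz $\Omega$ and $H$.
* **(F)** If $g$ is smooth and locally conformally flat, we take $H=0$. This covers $n=2$.
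* **(W)** If $g$ is smooth and $n\ge3$, we take normal coordinates for a conformal metric that agrees with $g$ at $y$ and has $\operatorname{Ric}(y)=0$. The logarithm of the conformal factor can be taken quadratic; see [LP, §5]. Then $H$ is bounded in $C^3$, and
$$
H=-\tfrac13h+O(|x|^3),\qquad h_{ij}(x)=\sum_{k,l} W_{ikjl}(y)x_kx_l .
$$
The symmetries of $W$ give $\operatorname{tr}h=0$, $\sum_j\partial_jh_{ij}=0$ and $h(x)x=0$.

Put $b=e^{-H/2}$. Let $\hat D$ be the Dirac operator of $e^H$ in the frame $e_i=\sum_j b_{ij}\partial_j$, and let $\hat\varphi=\Omega^{(n-1)/2}\varphi$. By conformal covariance, the densities $\langle D\varphi,\varphi\rangle dv_g$, $|D\varphi|^qdv_g$ and $|\varphi|^pdv_g$ equal the corresponding densities for $\hat D$, $\hat\varphi$ and $dx$.

Fix a small $d>0$. Multiply $H$ by a cutoff that equals $1$ on the ball $B_{3d}$, is supported in $B_{4d}$, and has gradient $O(1/d)$. This extends $\hat D$ to $\mathbb R^n$. Formula (3.1) becomes $\hat D=D_0+P$, where
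$$
P=\sum_{i,j}(b-\mathrm{Id})_{ij}\gamma_i\partial_j+\frac12\sum_{i,j}(\partial_jb_{ij})\gamma_i+\Theta,
$$
$$
\Theta=\frac14\sum_{i,j,k\ \text{distinct}}\big((\partial_{e_i}b)(b^{-1}-\mathrm{Id})\big)_{jk}\gamma_i\gamma_j\gamma_k .
$$
Indeed, the terms of (3.1) with a repeated index give $\frac12\sum(\operatorname{div}e_i)\gamma_i$. In the other terms one may replace $\nabla_{e_i}e_j$ by $\frac12[e_i,e_j]$, and the symmetric matrix $\partial_{e_i}b$ contributes nothing. Compare [AGHM].

The matrix $\Theta$ is Hermitian, and $|\Theta|\le C|H||\partial H|$. The operator $P$ is symmetric with respect to $dx$. Hölder's and Sobolev's inequalities give
$$
\|Pv\|_q\le Cd\|v\|_X,\qquad\text{and}\qquad \|Pv\|_q\le C\sigma\|v\|_X\ \text{ if }\operatorname{supp}v\subset B_\sigma,\tag{3.2}
$$
with $C$ independent of $d$ and $\sigma$. So for small $d$, the operator $\hat D:X\to L^q$ has an inverse bounded independently of $d$. A partition of unity and interpolation then give, on $M$,
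$$
\|\varphi\|_p\le C(\|D\varphi\|_q+\|\varphi\|_1).\tag{3.3}
$$
From now on constants may depend on $d$, unless stated otherwise.

**Lemma 4.** *Consider bubbles with $\varepsilon\to0$, $a=o(\varepsilon)$ and $|\xi|\asymp1$.*

*(i) In charts (L), $\|PU\|_q^2+|(PU,U)|\le C\|U\|^2_{L^q(B_d)}$.*

*(ii) In charts (W) with $n\le5$, $\|PU\|_q^2+|(PU,U)|\le C\varepsilon^{n-1}$.*

*(iii) In charts (W) with $n\ge6$,*
$$
\|PU\|_q\le C(|a|\varepsilon+\varepsilon^{5/2}),\qquad (PU,U)=-\kappa_n\varepsilon^4\mathcal W_y(\xi)+o(\varepsilon^4).
$$

*Proof.* Put $z=x-a$. We have $\ell\asymp\varepsilon+|x|$, $|U|\asymp\rho\ell=\varepsilon^{(n-1)/2}\ell^{1-n}$, and
$$
\partial_jU=-n\ell^{-2}z_jU-\rho\gamma_j\xi .\tag{3.4}
$$
Since $\langle\gamma_iU,U\rangle=0$ and $b$ is symmetric, we get the pointwise identity
$$
\langle PU,U\rangle=\rho^2\Big[\varepsilon\operatorname{tr}(b-\mathrm{Id})|\xi|^2+2\varepsilon\langle\gamma(z)\Theta\xi,\xi\rangle+\varepsilon^2\langle\Theta\xi,\xi\rangle+\langle\Theta\gamma(z)\xi,\gamma(z)\xi\rangle\Big].\tag{3.5}
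$$
Since $\operatorname{tr}H=0$, we have $\operatorname{tr}(b-\mathrm{Id})=\frac18|H|^2+O(|H|^3)$. All norms in the rest of this proof are taken over $B_{4d}$.

*Charts (L).* Here $|PU|\le C|U|$ and $|\langle PU,U\rangle|\le C\ell|U|^2$. On each dyadic shell in $\ell$, the integral of $\ell|U|^2$ is at most a constant times the squared $L^q$ norm of $U$ on that shell. Since $2/q>1$, summing gives $|(PU,U)|\le C\|U\|_q^2$. As $\|U\|_q\le C\|U\|_{L^q(B_d)}$, this proves (i).

*Charts (W): the norm of $PU$.* By (3.4) and the identities for $h$,
$$
\sum_{i,j} h_{ij}\gamma_i\partial_jU=n\ell^{-2}\gamma(h(x)a)U,\qquad \sum_j\partial_jb_{ij}=O(|x|^2).
$$
Hence $|PU|\le C(|a|+\ell^2)|U|$.

For $n\le4$ this gives $\|PU\|_q\le C\|\ell U\|_q\le C\varepsilon^{(n-1)/2}$. For $n\ge5$ we have $\|U\|_q\le C\varepsilon$. For $n=5$ we have $\|\ell^2U\|_q\le C\varepsilon^2$. For $n\ge6$ we have $\ell^2|U|\le C\varepsilon^{5/2}\ell^{-n/2}$, so $\|\ell^2U\|_q\le C\varepsilon^{5/2}$. This proves all the bounds on $\|PU\|_q$.

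*Charts (W): the energy.* For $n\le4$, (3.5) gives $|(PU,U)|\le C\int_{B_{4d}}\ell^3|U|^2\le C\varepsilon^{n-1}$.

Let $n\ge5$. We have
$$
\operatorname{tr}(b-\mathrm{Id})=\tfrac1{72}|h|^2+O(|x|^5),\qquad 
\Theta=\tfrac1{144}\sum_{i,j,k\ \text{distinct}}\sum_m h_{jm}(\partial_ih_{mk})\gamma_i\gamma_j\gamma_k+O(|x|^4).
$$
Insert the leading polynomials in (3.5), evaluated at $z$ instead of $x$. The pointwise error is $O((|a|\ell^2+\ell^4)|U|^2)$. Its integral is $O(\varepsilon^4)$ if $n=5$, and $O(|a|\varepsilon^3+\varepsilon^5|\log\varepsilon|)$ if $n\ge6$. The region $|z|\ge d$ contributes $O(\varepsilon^{n-1})$.

On $|z|<d$, the last two terms of (3.5) are now odd in $z$ and integrate to zero. Put $\Phi_{lijk}=\langle\gamma_l\gamma_i\gamma_j\gamma_k\xi,\xi\rangle$ for distinct indices, and $\Phi_{lijk}=0$ otherwise. Two-forms act skew-symmetrically, so the first two terms equal $\frac1{72}\varepsilon\rho^2Q(z)$, where
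$$
Q(z)=|h(z)|^2|\xi|^2+\sum\Phi_{lijk}\,z_l\,h_{jm}(z)\,\partial_ih_{mk}(z).
$$
This is a homogeneous quartic. Let $\mathbb E$ denote the standard Gaussian mean. We have
$$
\mathbb E|z|^4=n(n+2),\qquad \int_{\mathbb R^n}\frac{|z|^4\,dz}{(1+|z|^2)^n}=\frac{n(n+2)\,I}{(n-2)(n-4)} .
$$
Therefore
$$
\frac1{72}\int_{|z|<d}\varepsilon\rho^2Q=\frac{I\,\varepsilon^4\,\mathbb EQ}{72(n-2)(n-4)}+O(\varepsilon^n).\tag{3.6}
$$

It remains to compute $\mathbb EQ$. Wick's formula and the Bianchi identity give
$$
\mathbb E|h|^2=|W|^2+\sum W_{ikjl}W_{iljk}=\tfrac32|W|^2 .
$$
They also give
$$
\mathbb E\sum_m z_lh_{jm}\partial_ih_{mk}=\sum_{m,e}(W_{mejl}+W_{mlje})(W_{meki}+W_{mike}).
$$
The part of the first factor that is skew in $(j,l)$ is $\frac32W_{mejl}$. The part of the second factor that is skew in $(k,i)$ is $\frac32W_{meki}$. Since $\Phi_{lijk}=-\Phi_{jlki}$,
$$
\mathbb EQ=\tfrac32|W|^2|\xi|^2-\tfrac94\mathcal P,\qquad \mathcal P=\sum\Phi_{ijkl}W_{meij}W_{mekl}.
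$$
The Clifford relations give $\sum_{m,e}|\sum_{i,j}W_{meij}\gamma_i\gamma_j\xi|^2=2|W|^2|\xi|^2-\mathcal P$. Hence $\mathbb EQ=-\frac34\mathcal W_y(\xi)$. Substituting in (3.6) proves (ii) and (iii). ∎

## 4. Almost extremal sequences

Fix one of the three kinds of charts. We omit the sequence index $k$ where possible. A statement containing $\eta$ holds for each fixed $\eta>0$ and all large $k$.

**Proposition 5.** *Let $d$ be sufficiently small. Suppose that $\varphi=\varphi_k$ satisfies*
$$
\|D\varphi\|_q=1,\qquad (D\varphi,\varphi)\ge K-o(1),\qquad m:=\|\varphi\|_1\to0 .
$$
*Along a subsequence there are chart centres $y$, numbers $t\ge0$, and bubbles $U$ with $\varepsilon\to0$, $a=o(\varepsilon)$, $|\xi|\asymp1$, such that*
$$
(D\varphi,\varphi)-K\le-ct^2-(PU,U)+C\|PU\|_q^2+Cm^2,\tag{4.1}
$$
$$
\varepsilon^{(n-1)/2}\le\eta t+C_\eta m,\qquad \|D\varphi\|_1\le C(t+m).\tag{4.2}
$$
*Here $c>0$. Moreover, regard $\tilde U=\Omega^{-(n-1)/2}1_{B_d}U$ as a spinor on $M$. Then for each $1\le s<p$,*
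$$
\|\varphi-\tilde U\|_s\le\eta\,(t+\|PU\|_q)+C_\eta m .\tag{4.3}
$$

*Proof.* **Step 1: concentration.** This step is Lions's argument [L]. By (3.3), $\varphi$ is bounded in $L^p$, so it tends to $0$ in $L^q$. Pass to a subsequence along which
$$
\mu_k=|D\varphi|^qdv_g\rightharpoonup\mu,\qquad \langle D\varphi,\varphi\rangle dv_g\rightharpoonup\nu .
$$
Let $\chi$ be smooth and supported in a chart ball $B_\sigma$. Apply the Euclidean inequality and (3.2) to $\chi\hat\varphi$, and pass to the limit. This gives
$$
\Big|\int\chi^2d\nu\Big|\le(K+C\sigma)\Big(\int|\chi|^qd\mu\Big)^{2/q}.
$$
By approximation, $|\nu(S)|\le(K+C\sigma)\mu(S)^{2/q}$ for Borel sets $S$ of sufficiently small diameter. Subdividing, using $2/q>1$, and letting $\sigma\to0$, we get $|\nu(S)|\le K\mu(S)^{2/q}$ for all Borel sets.

Since $\nu(M)\ge K$, this gives $\mu(S)^{2/q}+(1-\mu(S))^{2/q}\ge1$. So $\mu(S)\in\{0,1\}$ for every $S$, and $\mu$ is a point mass.

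Let $y=y_k$ be the centre of a smallest closed metric ball of $\mu_k$-measure at least $\frac12$. It converges to the concentration point. We work in the chart at $y$.

**Step 2: localization.** Put
$$
f=1_{B_d}\hat D\hat\varphi,\qquad u=\hat D^{-1}f,\qquad v=D_0^{-1}f,
$$
$$
t_0=\|D\varphi\|_{L^q(M\setminus B_d)},\qquad t_1=t_0+\|\varphi\|_{L^q(M\setminus B_d)},\qquad t_2=\|\varphi\|_{L^p(M\setminus B_d)} .
$$
Then $t_0,t_1\to0$, and $t_2$ is bounded. Let $\chi$ equal $1$ on $B_d$ and be supported in $B_{2d}$. We have $\hat D(\chi\hat\varphi)=f+f'$, where $f'$ vanishes on $B_d$ and $\|f'\|_q\le Ct_1$. Thus
$$
\chi\hat\varphi=u+\hat D^{-1}f',\qquad u=v-\hat D^{-1}Pv.\tag{4.4}
$$
By symmetry of $\hat D$,
$$
(f,\chi\hat\varphi)=(\hat Du,u)+(\chi\hat\varphi,f')-(\hat D^{-1}f',f').
$$
The region $M\setminus B_d$ contributes at most $t_0t_2$ to $(D\varphi,\varphi)$. Hence
$$
(D\varphi,\varphi)\le(\hat Du,u)+Ct_1(t_1+t_2).\tag{4.5}
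$$
We also have the identities
$$
(\hat Du,u)=(D_0v,v)-(v,Pu)=(D_0v,v)-(Pv,v)+(Pv,\hat D^{-1}Pv).\tag{4.6}
$$

**Step 3: the bubble.** Let $0\le\zeta_\sigma\le1$ be a cutoff supported in $B_\sigma\subset B_d$ and equal to $1$ on $B_{\sigma/2}$. For fixed $\sigma$, Step 1 gives $\hat D((\chi-\zeta_\sigma)\hat\varphi)\to0$ in $L^q$. Hence $u-\zeta_\sigma\hat\varphi\to0$ in $X$. By (3.2), $\limsup\|Pu\|_q\le C\sigma$. Since $\sigma$ is arbitrary, $\|Pu\|_q\to0$.

Now (4.5), (4.6) and $\|v\|_X\le1$ give $\delta(v)\to0$. Write $v=U+w$ as in (2.2), and set
$$
t=t_0+\|w\|_X .
$$
Then $\|U\|_X\to1$, so $|\xi|\asymp1$. Moreover $|f|^q-I^{-1}V^n\to0$ in $L^1$. Therefore $a\to0$ and $\varepsilon\to0$.

The ball $\{|x-a|\le\varepsilon\}$ carries exactly half of $V^ndx$. So the smallest ball chosen in Step 1 has radius at most $(1+o(1))\varepsilon$. It follows that $\{|x|\le(1+o(1))\varepsilon\}$ carries a fraction at least $\frac12-o(1)$ of $V^ndx$. Since $V$ is strictly decreasing in $|x-a|$, rescaling by $\varepsilon$ shows that $a=o(\varepsilon)$.

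**Step 4: proof of (4.2).** We have $\langle D_0U,\xi\rangle=n\varepsilon V\rho|\xi|^2>0$. Hence, for large $k$,
$$
c\,\varepsilon^{\frac{n-1}2}\le(D_0U,\zeta_\sigma\xi)=(\hat\varphi,\hat D(\zeta_\sigma\xi))-(D_0w,\zeta_\sigma\xi)\le C_\sigma m+C\sigma^{n/p}\|w\|_X ,
$$
with $c$ and $C$ independent of $\sigma$. Taking $\sigma$ small proves the first estimate. The second follows from it, because $\|D_0U\|_1\le C\varepsilon^{(n-1)/2}$ and so $\|D\varphi\|_1\le C(t+\varepsilon^{(n-1)/2})$.

**Step 5: the exterior error.** Let $0\le\theta\le1$ be a cutoff that vanishes on $B_{d/2}$ and equals $1$ on $M\setminus B_d$. By (3.3),
$$
\|\theta^n\varphi\|_p\le C\|D\varphi\|_{L^q(M\setminus B_{d/2})}+C\|\theta^{n-1}\varphi\|_q .
$$
Hölder's inequality gives $\|\theta^{n-1}\varphi\|_q\le\|\theta^n\varphi\|_p^{\frac{n-1}{n+1}}m^{\frac2{n+1}}$. Absorbing this term and using (4.2), we get
$$
t_2\le C\big(t+\varepsilon^{\frac{n+1}2}+m\big)\le C(t+m).
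$$
Interpolation gives $t_1\le t_0+\eta t_2+C_\eta m$. After renaming $\eta$,
$$
t_1(t_1+t_2)\le\eta t^2+C_\eta(t_0^2+m^2).\tag{4.7}
$$

**Step 6: proof of (4.1) and (4.3).** We have $\|v\|_X^2=(1-t_0^q)^{2/q}\le1-t_0^q$. Insert $v=U+w$ in the last expression of (4.6), and use (2.2) and (3.2). This gives
$$
(\hat Du,u)\le K-Kt_0^q-(c_0-Cd)\|w\|_X^2-(PU,U)+C\|PU\|_q\|w\|_X+C\|PU\|_q^2 ,
$$
with $C$ independent of $d$. We fix $d$ at the outset so that $Cd\le c_0/2$. Combine this estimate with (4.5) and (4.7), for a small fixed $\eta$. Since $q<2$ and $t_0\to0$, the term $Kt_0^q$ dominates any fixed multiple of $t_0^2$. Young's inequality now gives (4.1).

By (4.4), on $B_d$ we have $\hat\varphi-U=w-\hat D^{-1}(Pv-f')$. With Step 5, this gives
$$
\|\varphi-\tilde U\|_p\le C(t+m+\|PU\|_q).
$$
Also $\|\varphi-\tilde U\|_1\le m+C\varepsilon^{(n-1)/2}$. Interpolation and (4.2) give (4.3). ∎

## 5. Proofs of Theorems 1 and 2

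### Theorem 1, closed case

If the inequality fails, there are $\varphi=\varphi_k$ with
$$
\|D\varphi\|_q=1,\qquad (D\varphi,\varphi)-K>k\|\varphi\|_q^2 .
$$
By (3.3), $k\|\varphi\|_q^2\le C(1+\|\varphi\|_q)$, so $\|\varphi\|_q\to0$. Apply Proposition 5 with charts (L).

By (4.3) with $s=q$ and Lemma 4(i), after absorbing a small multiple of $\|U\|_{L^q(B_d)}$,
$$
\|U\|_{L^q(B_d)}\le\eta t+C_\eta\|\varphi\|_q .
$$
Then (4.1) and Lemma 4(i), with $\eta$ small, give $(D\varphi,\varphi)-K\le C\|\varphi\|_q^2$. This is a contradiction. ∎

### Theorem 1, boundary case

Let $\Gamma$ be the chirality operator and $\nu$ the inner unit normal. The chiral bag condition reads $S\varphi=\varphi$ on $\partial M$, where $S=\pm\nu\cdot\Gamma$. The map $S$ is a unitary involution. It commutes with Clifford multiplication by vectors tangent to $\partial M$, and anticommutes with multiplication by $\nu$.

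Form the double of $M$ using a geodesic collar. The doubled metric $dx_n^2+g_{|x_n|}$ is Lipschitz. Glue the two copies of the spinor bundle by $S$.

Near a boundary point, trivialize the first copy by a frame $(e_1,\dots,e_{n-1},\partial_n)$. By Schur's lemma, $\Gamma$ is the complex volume element up to sign, so $S$ is a constant matrix in this trivialization. On the second copy use the same trivialization followed by $S$. Conjugation by $S$ changes only the sign of $\gamma_n$, which compensates for the reversal of the normal. So the glued operator has the local form (3.1) for the doubled metric. The proof of the closed case uses only this local form, and therefore applies.

A spinor satisfying the boundary condition doubles to a $W^{1,q}$ section. Hence
$$
2|(D\varphi,\varphi)|\le2^{2/q}\big(K\|D\varphi\|_q^2+B\|\varphi\|_q^2\big).
$$
Since $2/q-1=1/n$, this is the assertion. ∎

### Theorem 2(a) and (b)

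We first show that for each $\eta>0$ there are $N$ and $C_\eta$ with
$$
\|\varphi\|_1\le\eta\|D\varphi\|_1+C_\eta\|\Pi_N\varphi\|_2 .\tag{5.1}
$$
Otherwise there are $\varphi_j$ with $\|\varphi_j\|_1=1$, $\|D\varphi_j\|_1\le1/\eta$ and $\|\Pi_j\varphi_j\|_2\to0$. A parametrix of $D$ has a kernel that is continuous off the diagonal and is $O(\operatorname{dist}^{1-n})$, so it is compact on $L^1$. A subsequence of $\varphi_j$ therefore converges in $L^1$. The limit has norm one and is orthogonal to every eigenspinor, which is impossible.

Suppose that (a) or (b) fails. In case (a), omit the term $A\|\varphi\|_r^2$ in what follows. The inequalities hold on the finite-dimensional space $\ker D$ when $B$ is large. So there are $\varphi=\varphi_k$ with $\|D\varphi\|_q=1$ and
$$
(D\varphi,\varphi)-K>A\|\varphi\|_r^2+k\pi_k^2,\qquad \pi_k=\|\Pi_k\varphi\|_2 .\tag{5.2}
$$
By (3.3) and (5.1), $\|\varphi\|_p\le C(1+\pi_k)$. Thus (5.2) forces $\pi_k\to0$. By (5.1), $\varphi\to0$ in $L^1$, and hence in $L^s$ for all $s<p$.

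Proposition 5 therefore applies. We use charts (F) if we are in case (a) with $g$ locally conformally flat, and charts (W) otherwise. Combining (4.2) with (5.1) gives
$$
m+\varepsilon^{(n-1)/2}\le\eta t+C_\eta\pi_k .\tag{5.3}
$$

In case (a), either $P=0$ or Lemma 4(ii) applies. So (4.1) and (5.3) give
$$
(D\varphi,\varphi)-K\le-ct^2+C(\varepsilon^{n-1}+m^2)\le C\pi_k^2,
$$
which contradicts (5.2).

In case (b), put $\beta=J^{2/r}|\xi|^2\varepsilon^4$. Since $n\ge6$, the integral $J$ is finite, and dominated convergence gives $\|\tilde U\|_r^2=(1+o(1))\beta$. By Lemma 4(iii),
$$
\|PU\|_q^2=o(\beta),\qquad -(PU,U)\le(A_*+o(1))\beta .
$$
By (4.3) and (5.3),
$$
\big|\|\varphi\|_r^2-\beta\big|\le\eta(\beta+t^2)+C_\eta\pi_k^2 .
$$
Hence (4.1) yields
$$
(D\varphi,\varphi)-K-A\|\varphi\|_r^2\le-ct^2-(A-A_*-o(1))\beta+C\eta(\beta+t^2)+C_\eta\pi_k^2 .
$$
For small $\eta$ and large $k$, the right side is at most $C_\eta\pi_k^2$. This contradicts (5.2). ∎

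### Theorem 2(c)

Choose $y$ and a unit spinor $\xi$ maximizing $\mathcal W_y(\xi)$. In a chart (W) at $y$, take $\hat\varphi=\chi U$. Here $a=0$, $\varepsilon\to0$, and $\chi$ is the cutoff from Step 2 of Section 4.

Put $R=\hat D\hat\varphi-D_0U$. Lemma 4(iii) and the decay of $U$ give $\|R\|_q=O(\varepsilon^{5/2})$. Since $5q/2>4$, we have $\|R\|_q^q=o(\varepsilon^4)$. Moreover
$$
(U,R)=(PU,U)+O(\varepsilon^{n-1}),\qquad (D\varphi,\varphi)=(D_0U,U)+(PU,U)+O(\varepsilon^{n-1}).
$$
For $1<q\le2$ there is the pointwise bound
$$
\big||F+R|^q-|F|^q-q|F|^{q-2}\langle F,R\rangle\big|\le C|R|^q .
$$
With (2.1), it gives $K\|D\varphi\|_q^2=(D_0U,U)+2(U,R)+o(\varepsilon^4)$. Therefore
$$
(D\varphi,\varphi)-K\|D\varphi\|_q^2=\kappa_n\varepsilon^4\mathcal W_y(\xi)+o(\varepsilon^4)=(A_*+o(1))\|\varphi\|_r^2 .
$$
Finally, $\|\varphi\|_r\asymp\varepsilon^2$ and $\|\varphi\|_1=O(\varepsilon^{(n-1)/2})$. By interpolation, $\|\varphi\|_s=o(\|\varphi\|_r)$ for $s<r$. Both assertions of (c) follow. ∎

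## 6. Proof of Theorem 3

We express the Green operator of $M_L$ by the method of images. The images have alternating signs, and the interaction of a bubble with its two nearest images lowers $(D\varphi,\varphi)$. We show that this effect dominates all errors, uniformly in the scale of the bubble.

### The method of images

Put $\Lambda=e^L$, $\tau=\Lambda^{-(n-1)/2}$ and $(Tv)(x)=\Lambda^{(n-1)/2}v(\Lambda x)$. The symmetric form $(D_0v,v')$ on $X$ is invariant under $T$.

The cylinder $\mathbb R\times S^{n-1}$ is conformal to $\mathbb R^n\setminus\{0\}$. Under this identification, spinors on $M_L$ become spinors $\varphi$ on $\mathbb R^n\setminus\{0\}$ with $T\varphi=-\varphi$. Rotations of the circle become dilations. Let
$$
\mathcal A=\{\,|\log|x||<L/2\,\},\qquad \mathcal A'=\{\,|\log|x||<L/2-\sqrt L\,\}.
$$
Thus $\mathcal A$ is a fundamental domain. Given $\varphi$, put
$$
f=1_{\mathcal A}D_0\varphi,\qquad v=D_0^{-1}f .
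$$
Then $\|D\varphi\|_q=\|f\|_q$.

The spinor $v$ is bounded near $0$ and is $O(|x|^{1-n})$ at infinity. So $\sum_{j\in\mathbb Z}(-1)^jT^jv$ converges locally in $L^p$ on $\mathbb R^n\setminus\{0\}$. It differs from $\varphi$ by a harmonic spinor on $M_L$. By the Lichnerowicz formula such a spinor is parallel, and by antiperiodicity it vanishes. Hence
$$
(D\varphi,\varphi)-K\|D\varphi\|_q^2=-\delta(v)+(Ef,f),\tag{6.1}
$$
where $E$ is the symmetric operator on $\mathcal A$ with kernel
$$
E(x,y)=\sum_{j\ne0}(-1)^jG(\Lambda^{j/2}x-\Lambda^{-j/2}y).
$$
Since $G$ is odd, $E(x,x)=0$.

The terms $j=\pm1$ are bounded from $L^q$ to $L^p$, uniformly in $L$, by the Hardy–Littlewood–Sobolev inequality. Suppose that $L$ is large, and that either $|j|\ge2$ or one of $x,y$ lies in $\mathcal A'$. Then the lengths of $\Lambda^{j/2}x$ and $\Lambda^{-j/2}y$ differ by a factor of at least $2$. So the $j$-th term is bounded by
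$$
C\tau^{|j|}(|x|^{1-n}+|y|^{1-n}).\tag{6.2}
$$
The functions $1$ and $|x|^{1-n}$ have $L^p$ norms $O(\tau^{-1/2})$ on $\mathcal A$, and $o(\tau^{-1/2})$ on $\mathcal A'$, as $L\to\infty$. Thus $\|E\|_{q\to p}\le C$ and $\|E1_{\mathcal A'}\|_{q\to p}\to0$. By symmetry, for $h\in L^q(\mathcal A)$,
$$
|(Eh,h)|\le o(1)\|h\|_q^2+C\|h\|^2_{L^q(\mathcal A\setminus\mathcal A')} .\tag{6.3}
$$

Suppose now that (1.2) fails along a sequence $L\to\infty$. Since $\ker D=0$, we may assume that there are spinors with
$$
\|D\varphi\|_q=1,\qquad (D\varphi,\varphi)\ge K .\tag{6.4}
$$

### Step 1: positioning the bubble

By averaging over rotations of the circle, we may assume that $\int_{\mathcal A\setminus\mathcal A'}|f|^q\le2/\sqrt L$. Then (6.1), (6.3) and (6.4) give $\delta(v)\to0$. By (2.2), $\|f-D_0U_0\|_q\to0$ for some bubbles $U_0$.

Dilate $\varphi$ and $U_0$ so that the parameters of $U_0$ satisfy $|a_0|^2+\varepsilon_0^2=1$. Now $\|1_{\mathcal A_0}D_0\varphi-D_0U_0\|_q\to0$, where $\mathcal A_0$ is a dilate of $\mathcal A$. Any bubble with $|a|^2+\varepsilon^2$ close to $1$ satisfies
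$$
V(x)\le C\varepsilon(1+|x|)^{-2}\qquad\text{for }x\notin Z:=\{\tfrac12<|x|<2\}.\tag{6.5}
$$
In particular $\|D_0U_0\|_{L^q(\mathbb R^n\setminus\mathcal A)}\to0$. So $\mathcal A\cap\mathcal A_0$ carries mass $1-o(1)$ of $|D_0\varphi|^q$, while each of $\mathcal A$ and $\mathcal A_0$ carries mass $1$.

Redefine $f$ and $v$ using the dilated $\varphi$ and the annulus $\mathcal A$. It follows that $\|v-U_0\|_X\to0$, and so $\delta:=\delta(v)\to0$.

Write $v=U+w$ as in (2.2). Then $\|U-U_0\|_X\to0$, so $\|V^n-V_0^n\|_1\to0$. Translating and rescaling $V_0$ to centre $0$ and scale $1$, we see that $\varepsilon/\varepsilon_0\to1$ and $|a-a_0|=o(\varepsilon_0)$. Therefore
$$
|a|^2+\varepsilon^2\to1,\qquad|\xi|\asymp1,
$$
and (6.5) holds for $U$. No lower bound on $\varepsilon$ is assumed.

Put $F=D_0U$ and $h=f-F=D_0w$. Write $F_{\mathcal A}=1_{\mathcal A}F$ and $h_{\mathcal A}=1_{\mathcal A}h$. Then
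$$
(Ef,f)=(Eh_{\mathcal A},h_{\mathcal A})+2(EF_{\mathcal A},h_{\mathcal A})+(EF_{\mathcal A},F_{\mathcal A}).\tag{6.6}
$$
We estimate the three terms in turn.

### Step 2: the quadratic error

We first strengthen (2.2) to a weighted bound, of the kind used by Figalli and Zhang [FZ]:
$$
\mathcal B:=\int_{\mathbb R^n}(|F|+|h|)^{q-2}|h|^2\le C\delta .\tag{6.7}
$$
The Hessian of $|\cdot|^q$ at $z\neq0$ is at least $q(q-1)|z|^{q-2}$. So, pointwise,
$$
|F+h|^q\ge|F|^q+q|F|^{q-2}\langle F,h\rangle+c(|F|+|h|)^{q-2}|h|^2 .
$$
Integrate, and use (2.1) and the convexity of $s\mapsto s^{2/q}$. This gives
$$
K\|f\|_q^2\ge(F,U)+2(U,h)+c\mathcal B .
$$
On the other hand, $(f,v)=(F,U)+2(U,h)+(h,w)$. Thus $c\mathcal B\le\delta+C\|w\|_X^2\le C\delta$, which is (6.7).

By Hölder's inequality,
$$
\|h\|^2_{L^q(\mathcal A\setminus\mathcal A')}\le\mathcal B\,\big\||F|+|h|\big\|^{2-q}_{L^q(\mathcal A\setminus\mathcal A')} .
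$$
The last norm tends to $0$, by (6.5) and $\|h\|_q^2\le C\delta$. So (6.3) gives
$$
|(Eh_{\mathcal A},h_{\mathcal A})|\le o(1)\,\delta .\tag{6.8}
$$

### Step 3: the cross term

Put $\Psi=EF_{\mathcal A}$. Apply Young's inequality separately where $|h|\le|F|$ and where $|h|>|F|$. Since $|F|^{2-q}\asymp V$, this gives
$$
|(\Psi,h_{\mathcal A})|\le\eta\mathcal B+C_\eta\int_{\mathcal A}\big(V|\Psi|^2+|\Psi|^p\big).\tag{6.9}
$$
We claim that
$$
\int_{\mathcal A}\big(V|\Psi|^2+|\Psi|^p\big)=o(\tau\varepsilon^n).\tag{6.10}
$$

Let $U_{\mathcal A}=D_0^{-1}F_{\mathcal A}$. Then
$$
|U_{\mathcal A}(x)|\le C\int|x-y|^{1-n}V(y)^{\frac{n+1}2}dy\le C|U(x)| .
$$
By scaling, the last inequality reduces to the elementary case $a=0$, $\varepsilon=1$. On $\mathcal A$ we have $\Psi=\sum_{j\ne0}(-1)^jT^jU_{\mathcal A}$. So (6.5) gives
$$
|\Psi(x)|\le C\tau\varepsilon^{\frac{n-1}2}(1+|x|^{1-n}),\qquad x\in\mathcal A .
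$$
Integrating, and using $\tau^p=\Lambda^{-n}$ and (6.5), we obtain
$$
\int_{\mathcal A}|\Psi|^p\le C\varepsilon^n\Lambda^{-n/2}=C\tau\varepsilon^n\Lambda^{-1/2},
$$
$$
\int_{\mathcal A\setminus Z}V|\Psi|^2\le C\tau^2\varepsilon^nL\Lambda^{\frac{n-2}2}=C\tau\varepsilon^nL\Lambda^{-1/2}.
$$

It remains to show that $\int_ZV|\Psi|^2\le C\tau^2\varepsilon^n$. For $n\ge3$ this follows from $\int_ZV\le\varepsilon\int_Z|x-a|^{-2}\le C\varepsilon$.

For $n=2$ we use $E(x,x)=0$. When $\frac14\le|x|,|y|\le4$, termwise differentiation gives $|\nabla_yE|\le C\tau$. Together with (6.2), this shows that for $x\in Z$ and $y\in\mathcal A$,
$$
|E(x,y)|\le C\tau\min(1,|x-y|)(1+|y|^{-1})\le C\tau\big(|x-a|^{1/2}+|y-a|^{1/2}\big)(1+|y|^{-1}).
$$
Integrate against $|F(y)|\le C\varepsilon^{3/2}\ell(y)^{-3}$, using (6.5) near $y=0$. This gives $|\Psi|\le C\tau\varepsilon^{1/2}\ell^{1/2}$ on $Z$. Hence
$$
\int_ZV|\Psi|^2\le C\tau^2\varepsilon^2\int_Z\ell^{-1}\le C\tau^2\varepsilon^2 .
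$$
This proves (6.10) in all dimensions.

### Step 4: the interaction of the bubble with its images

Put $\beta_j=(F,T^jU)$, so that $\beta_j=\beta_{-j}$. By symmetry and $T$-invariance,
$$
\beta_j-(F_{\mathcal A},T^jU_{\mathcal A})=(F-F_{\mathcal A},\,T^jU+T^{-j}U_{\mathcal A}).
$$
Therefore
$$
\Big|(EF_{\mathcal A},F_{\mathcal A})-2\sum_{j\ge1}(-1)^j\beta_j\Big|\le C\sum_{j\ne0}\int_{\mathbb R^n\setminus\mathcal A}|F||T^jU| .\tag{6.11}
$$
The spinor $T^jU$ is the bubble with parameters $a'=\Lambda^{-j}a$, $\varepsilon'=\Lambda^{-j}\varepsilon$ and the same $\xi$. For $j\ge1$, by (6.5), the $j$-th integral in (6.11) is at most
$$
C\tau^j\varepsilon^n\int_{\mathbb R^n\setminus\mathcal A}(1+|x|)^{-n-1}|x-a'|^{1-n}dx\le C\tau^j\varepsilon^n\Lambda^{-1/2}.
$$
For $j\le-1$, substitute $x\mapsto x/|x|^2$. This preserves $\mathcal A$. It turns the integral into one of the same form, with $j$ replaced by $-j$ and $(a,\varepsilon)$ replaced by $(a,\varepsilon)/(|a|^2+\varepsilon^2)$. So the right side of (6.11) is $o(\tau\varepsilon^n)$.

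We now compute $\beta_j$ for $j\ge1$. Write $\ell'=(\varepsilon'^2+|x-a'|^2)^{1/2}$. The Clifford identities of Section 2 give
$$
\beta_j=n|\xi|^2\tau^j\varepsilon^n\int_{\mathbb R^n}\frac{\varepsilon\varepsilon'+(x-a)\cdot(x-a')}{\ell^{n+2}\,\ell'^{\,n}}\,dx .
$$
We have
$$
(x-a)\ell^{-n-2}=-\tfrac1n\nabla\ell^{-n},\qquad \operatorname{div}\big((x-a')\ell'^{-n}\big)=n\varepsilon'^2\ell'^{-n-2}.
$$
Integration by parts therefore yields
$$
\beta_j=n|\xi|^2\tau^j\varepsilon^n\int_{\mathbb R^n}(\ell\ell')^{-n}\Big(\frac{\varepsilon\varepsilon'}{\ell^2}+\frac{\varepsilon'^2}{\ell'^2}\Big)dx .
$$

The integrand is positive. On $\{|x-a'|\le\varepsilon'\}$ we have $\ell\le C$, so the second term shows that the integral is at least some $c>0$.

For an upper bound, note that $\ell+\ell'\ge|(a,\varepsilon)-(a',\varepsilon')|\ge\frac12$. Since $\varepsilon'\le\varepsilon\le\ell$ and $\varepsilon'\le\ell'$, the integrand is at most
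$$
C\varepsilon'\min(\ell,\ell')^{-n-1}\le C\big(\varepsilon\ell^{-n-1}+\varepsilon'\ell'^{-n-1}\big).
$$
The integral of the right side is a constant depending only on $n$.

Hence $c\tau^j\varepsilon^n\le\beta_j\le C\tau^j\varepsilon^n$, uniformly in $j\geq1$ and along the sequence. Since $\tau\to0$, (6.11) gives, for large $L$,
$$
(EF_{\mathcal A},F_{\mathcal A})=-2\beta_1+o(\tau\varepsilon^n)\le-c\tau\varepsilon^n .\tag{6.12}
$$

### Conclusion

Combine (6.1), (6.4), (6.6)–(6.10) and (6.12). For each fixed $\eta>0$ we obtain
$$
0\le-\big(1-C\eta-o(1)\big)\delta-\big(c-C_\eta\,o(1)\big)\tau\varepsilon^n .
$$
For small $\eta$ and large $L$, the right side is strictly negative. This contradiction proves (1.2).

Inequality (1.2) is conformally invariant. Apply it to an eigenspinor of a metric $\tilde g\in[g]$ with eigenvalue $\lambda$. Since $\|\varphi\|_q^2\le\operatorname{Vol}(\tilde g)^{1/n}\|\varphi\|_2^2$, we get
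$$
|\lambda|\operatorname{Vol}(\tilde g)^{1/n}>K^{-1}.
$$
On the other hand, $\lambda^+_{\min}\le K^{-1}$ on every closed spin manifold of dimension $n\ge2$ [AGHM]. Thus $\lambda^+_{\min}(M_L)=K^{-1}$. Since our inequalities are strict, this value is attained neither by a metric nor by a spinor. ∎
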